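\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in,a4paper]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\top}
\newcommand{\br}{\mathbb{R}}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\Nest}{\textsc{Nest}}
\newcommand{\Chain}{\textsc{Chain}}

\begin{document}

\title{Nested Epoch Step Sizes for Gradient Descent in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic question about gradient descent is how fast it can be made by the choice of step size alone. On general smooth convex functions, the known guarantees for both adaptive and predetermined step sizes are polynomial in the inverse accuracy $1/\epsilon$, even in two variables. In this paper, we nest epoch-wise step size rules inside one another, and obtain two methods: NGD and its Barzilai-Borwein variant NGD-BB. They use no momentum, line search, function values or problem constants. We prove that, in any fixed dimension $d$, NGD finds a point with gradient norm at most $\epsilon$ in $O(\log^d(1/\epsilon))$ steps on every smooth convex function that has a minimizer. On strongly convex functions with condition number $\kappa$, NGD-BB halves the gradient norm every $O(\log^d(2\kappa))$ steps. We also prove that $\Omega(\log^d(1/\epsilon))$ steps are necessary in the convex case for every deterministic rule with bounded step lengths, so the exponent $d$ is exact in this class.
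\end{abstract}

\section{Introduction}
Consider the unconstrained problem
\begin{equation}\label{eq:problem}
    \min_{x\in\br^d}\ f(x),
\end{equation}
where $f$ is convex and $\nabla f$ is $L$-Lipschitz continuous. Gradient descent (GD) for \eqref{eq:problem} is the iteration
\begin{equation}\label{eq:gd}
    x_{t+1}=x_t-\eta_t\nabla f(x_t).
\end{equation}
A \emph{step size rule} chooses $\eta_t$ from what has been observed at $x_0,\dots,x_t$. No other point is evaluated, and no step is rejected. With $\eta_t=1/L$, GD needs $O(1/\epsilon)$ steps to reach accuracy $\epsilon$. It needs $O(\kappa\log(1/\epsilon))$ steps if $f$ is $\mu$-strongly convex and $\kappa=L/\mu$. Momentum replaces $1/\epsilon$ and $\kappa$ by their square roots, which is optimal in high dimension \cite{nemirovski,nesterov}. In fixed dimension, cutting-plane methods need only $O(\log(1/\epsilon))$ queries \cite{nemirovski}, but they must be free to place these queries anywhere.

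Much work has asked what can be gained without leaving the form \eqref{eq:gd}. The silver step sizes of Altschuler and Parrilo \cite{silver1,silver2} achieve $O(\epsilon^{-0.787})$ and $O(\kappa^{0.787}\log(1/\epsilon))$; see Grimmer et al.\ \cite{grimmer} for the gradient norm. If the step sizes and the number of steps are fixed in advance, a polynomial dependence cannot be avoided even for quadratics on the line, by Markov's inequality for polynomials. Among adaptive rules, the Barzilai-Borwein (BB) method \cite{bb} is superlinear on two-dimensional quadratics. Superlinear convergence can fail on quadratics for $d\ge4$ \cite{li}, and the worst-case asymptotic rate on quadratics is studied in \cite{yang}. The adaptive rules of \cite{malitsky,adabb} apply to general convex functions and have complexity $O(1/\epsilon)$. As Wright \cite{wright} notes, the worst-case bounds known for adaptive step lengths are essentially those of a constant step.

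Exponential gains are known when $f$ has special structure, and two such results are the closest to ours. Kelner et al.\ \cite{kelner} nest long and short steps for sums of well-conditioned functions acting on mutually orthogonal subspaces. Davis et al.\ \cite{davis} alternate epochs of short steps with Polyak steps, in the spirit of the ravine method \cite{gelfand}. They obtain a local $O(\log^2(1/\epsilon))$ bound under fourth-order growth, a constant-rank condition and knowledge of the optimal value. Their bound does not require convexity or a fixed dimension. These results raise the question whether step sizes alone can give a polylogarithmic complexity on \emph{every} smooth convex function of $d$ variables. As far as we know, this has been open even for $d=2$.

{\bf Contributions.} We answer this question and determine the power of the logarithm. Let $D$ bound the distance from $x_0$ to a minimizer.
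\begin{itemize}
\item[(i).] We propose a step size rule, nested gradient descent (NGD), that reaches $\|\nabla f(x_t)\|\le\epsilon$ in $O_d(\log^d(2+LD/\epsilon))$ steps when its initial radius is $D$. An arbitrary initial radius enters the bound only through logarithms (Theorem \ref{thm:upper}).
\item[(ii).] We let the BB formula choose this radius. For strongly convex $f$, the resulting method NGD-BB halves the gradient norm every $O_d(\log^d(2\kappa))$ steps, without knowing $L$ or $\mu$ (Theorem \ref{thm:bb}).
\item[(iii).] We show that every deterministic rule needs $\Omega_d(\log^d(LD/\epsilon))$ steps, unless it takes steps longer than a fixed power of $LD/\epsilon$ times $D$ (Theorem \ref{thm:lower}). Such a rule may use function values, negative step sizes and all problem constants.
\end{itemize}
The constants hidden in $O_d$ grow very fast with $d$. These are complexity results, and we make no claim about practical performance.

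Section \ref{sec:bb} recalls the epoch-wise BB step size, which NGD-BB adapts to set its radius. Section \ref{sec:ngd} presents and analyzes NGD and NGD-BB. Section \ref{sec:lower} proves the lower bound, and Section \ref{sec:con} concludes.

\section{The Epoch-Wise Barzilai-Borwein Step Size}\label{sec:bb}
Given two points with difference $s$ and gradient difference $y$, the BB step size is $\|s\|^2/s^\T y$. If $f$ is $\mu$-strongly convex and $s\neq0$, then $\mu\|s\|^2\le s^\T y\le L\|s\|^2$, and hence
\begin{equation}\label{eq:bb-range}
    \frac1L\le\frac{\|s\|^2}{s^\T y}\le\frac1\mu .
\end{equation}
Tan, Ma, Dai and Qian \cite{tan} carried this step size over to stochastic methods by treating a whole epoch of $m$ steps as one move. They form $s$ and $y$ from the snapshots $\tilde x_{k-1},\tilde x_k$ at the ends of an epoch, and use
\begin{equation}\label{eq:tan}
    \eta_k=\frac1m\cdot\frac{\|s\|^2}{s^\T y}
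\end{equation}
throughout the next epoch.

Our rule resembles \eqref{eq:tan} in two ways. The first is that the step size is decided from the net effect of an epoch, so individual steps need not decrease $f$. The second is the factor $1/m$. It keeps the sum of the steps in an epoch fixed, while the sum of their squares tends to zero as $m$ grows. In \cite{tan} this suppresses the variance of the gradient estimates. Here it suppresses the overshoot across the narrow valleys of $f$.

The new ingredient is to run a complete epoch method of lower dimension before each of the $m$ steps. Its task is to turn the gradient away from the directions that have just been used.

\begin{remark}
We also use normalized steps with geometrically decreasing lengths, which are classical in subgradient optimization \cite{goffin}. Adjusting a step size according to whether the iterates oscillate or advance goes back to Kesten \cite{kesten}.
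\end{remark}

\section{Nested Step Sizes for Gradient Descent}\label{sec:ngd}
This section relies on the following assumption only.
\begin{assumption}\label{assump}
The function $f:\br^d\to\br$ is convex, has a minimizer $x^*$, and satisfies $\|\nabla f(x)-\nabla f(y)\|\le L\|x-y\|$ for all $x,y$.
\end{assumption}
The methods stop if they meet a zero gradient. Otherwise, we write \eqref{eq:gd} as
\[
x_{t+1}=x_t-h_tu(x_t),\qquad u(x)=\nabla f(x)/\|\nabla f(x)\|,\qquad h_t=\eta_t\|\nabla f(x_t)\|>0 .
\]
A \emph{run} is a block of consecutive iterates. Its \emph{length} is $\sum h_t$, its \emph{energy} is $\sum h_t^2$, and its \emph{displacement} is the distance between its first and last points. We denote by $P_N$ the orthogonal projection onto a subspace $N$.

\subsection{NGD Method}
We first fix constants that depend only on $d$. Let $\beta=1/(2\sqrt{d+1})$, and let $\Xi$ be a finite set of unit vectors such that every unit vector is within $\beta$ of one of them. Put
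\[
K=\lceil 10|\Xi|/\beta\rceil,\qquad \nu_*=1/(800K^2),\qquad \theta_0=1,\qquad \Lambda_0=C_0=0 .
\]
For $j=1,\dots,d$, define in the order shown
\begin{equation}\label{eq:constants}
\begin{aligned}
&\tau=\frac1{60j}\Big(\frac{\theta_{j-1}}{2j}\Big)^j,\qquad a=\frac{12}{\tau},\qquad c=\frac{\tau}{2j},\qquad \nu=\min\Big\{\frac{c^2}{100},\frac{\nu_*}2\Big\},\\
&m=\Big\lceil\max\Big\{\frac{4K}{c},\frac{2ja^2}{\nu}\Big\}\Big\rceil,\qquad p=\Big\lceil\log_2\frac{2jm}{\nu}\Big\rceil,\qquad A=j\big(a+m(2K)^p\Lambda_{j-1}\big),\\
&\theta_j=\min\Big\{\frac\tau3,\frac1{4000A}\Big\},\qquad \Lambda_j=2A,\qquad C_j=4jm\big(1+(8K^2)^pC_{j-1}\big).
\end{aligned}
\end{equation}
The dependence of $\tau,a,c,\nu,m,p,A$ on $j$ is suppressed. Note that
\begin{equation}\label{eq:simple}
a>3,\qquad a/m\le c\le1,\qquad \nu\le 10^{-3},\qquad p\ge1,\qquad \theta_j\le\theta_{j-1}/2 .
\end{equation}

NGD (Algorithm \ref{alg:ngd}) is built from the two routines in Algorithms \ref{alg:nest} and \ref{alg:chain}. All routines act on one current iterate $x$, and $x_{\rm in}$ denotes its value on entry to a call. Each call applies its tests on entry and after every step, including the steps taken by the calls nested in it. When a test fires, the call returns at once and its nested calls are abandoned. If several tests fire together, the outermost one has priority.

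\begin{algorithm}[ht]
\caption{$\Nest(N,r)$, for a subspace $N$ of dimension $j$ and a radius $r>0$}\label{alg:nest}
\begin{algorithmic}
\STATE \textbf{Turn test}: $\dist(u(x),N)\ge\theta_j$
\STATE \textbf{Exit test} (during epoch $0$ only): $\|x-x_{\rm in}\|\ge r$
\FOR{epochs $k=0,1,\cdots$}
    \STATE $\tilde x_k=x$, \ $\rho_k=2^{-k}r$
    \FOR{sweeps $1,\cdots,m$}
        \STATE $V=\{0\}$
        \FOR{$i=1,\cdots,j$}
            \STATE Choose a subspace $N'$ of dimension $j-1$ with $V\subseteq N'\subset N$
            \STATE $\Chain(N',c\rho_k,p)$
            \STATE $V=V+\mathrm{span}\{P_Nu(x)\}$
            \STATE $x=x-\frac1m\cdot a\rho_k\,u(x)$ \hfill $\triangleright$ main step
        \ENDFOR
    \ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Chain(N,r,q)$ for $q\ge1$, where $\Chain(N,r,0)$ means $\Nest(N,r)$}\label{alg:chain}
\begin{algorithmic}
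\STATE \textbf{Turn test}: $\dist(u(x),N)\ge\theta_{\dim N}$
\STATE \textbf{Exit test}: $\|x-x_{\rm in}\|\ge r$
\LOOP
    \STATE $\Chain(N,r/(4K),q-1)$
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Nested Gradient Descent (NGD)}\label{alg:ngd}
\begin{algorithmic}
\STATE \textbf{Parameters}: initial point $x_0$, initial radius $r_0>0$
\FOR{$l=0,1,\cdots$}
    \STATE $\Nest(\br^d,2^lr_0)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{remark}
Some comments may help in reading these algorithms.
\begin{enumerate}
\item The iterate changes only in main steps, and each of them has the form \eqref{eq:gd}. Thus NGD is a step size rule.
\item For $N=\{0\}$ the turn test fires on entry, which ends the recursion. For $N=\br^d$ it never fires.
\item For $d=2$, the inner calls act like a bisection across a valley. They continue until the gradient turns away from the crossing direction, and the outer main step then advances along the valley.
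\item The purpose of $\Chain$ is to lower the energy of a call while keeping the same threshold $\theta_j$.
\end{enumerate}
\end{remark}

\subsection{Complexity Analysis}
We begin with the standard distance inequality.

\begin{lemma}\label{lem:fejer}
Let $x_s,\dots,x_{s'}$ be a run with energy $E$, and let $f(z)\le f(x_t)$ for $s\le t<s'$. Then
\[
\|x_{s'}-z\|^2+2\sum_{t=s}^{s'-1}h_t\,u(x_t)^\T(x_t-z)=\|x_s-z\|^2+E,
\]
and every term of the sum is nonnegative.
\end{lemma}
\begin{proof}
Expand $\|x_{t+1}-z\|^2$ and add over $t$. Convexity gives $\nabla f(x_t)^\T(x_t-z)\ge f(x_t)-f(z)\ge0$.
\end{proof}

The next lemma says that a run of small energy cannot wander for long in a small region. It adapts the length bound for steepest descent curves \cite{manselli,daniilidis} to runs along which $f$ need not decrease.

\begin{lemma}\label{lem:length}
Suppose that a run has energy $E\le r^2/100$ and contains $M$ sub-runs, with no step in common, each of displacement at least $r$. Then the set of its iterates has diameter at least $Mr/K$.
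\end{lemma}
\begin{proof}
Number the run from $0$ and assume $M\ge1$. Call $t$ a \emph{record} if $f(x_t)\le f(x_s)$ for all $s\le t$, and let $\pi(t)$ be the last record not exceeding $t$. Lemma \ref{lem:fejer} with $z=x_{\pi(t)}$ gives $\|x_t-x_{\pi(t)}\|\le r/10$.

Let $t_0=0$, and let $t_{i+1}$ be the first record after $t_i$ with $\|x_{t_{i+1}}-x_{t_i}\|\ge r/4$. If an interval $(s,s']$ contains no $t_i$, then $x_{\pi(s)}$ and $x_{\pi(s')}$ are within $r/4$ of the same point $x_{t_i}$. In that case $\|x_{s'}-x_s\|\le r/2+r/5<r$. Hence each of the $M$ sub-runs contributes a new $t_i$, and the points $z_i=x_{t_i}$ exist for $0\le i\le M$.

For $i<j\le k$, apply Lemma \ref{lem:fejer} to the run from $z_i$ to $z_j$ with $z=z_k$. It gives $\|z_j-z_k\|^2\le\|z_i-z_k\|^2+E$, that is,
\begin{equation}\label{eq:acute}
2(z_j-z_i)^\T(z_k-z_i)\ge\|z_j-z_i\|^2-E .
\end{equation}
Taking $j=i+1$, we get $\|z_k-z_i\|\ge\frac12(r/4-r/25)>r/10$ for all $k>i$. The right-hand side of \eqref{eq:acute} is therefore always positive.

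Fix $i<M$. The unit vectors $w_k=(z_k-z_i)/\|z_k-z_i\|$, $k>i$, have nonnegative pairwise inner products. Let $\bar w$ be the point of least norm in their convex hull. By Carath\'eodory's theorem it is a convex combination of at most $d+1$ of them, so $\|\bar w\|^2\ge1/(d+1)=4\beta^2$. Moreover $\bar w^\T w_k\ge\|\bar w\|^2$ for all $k>i$. Choosing $\xi_i\in\Xi$ within $\beta$ of $\bar w/\|\bar w\|$, we obtain
\[
\xi_i^\T(z_k-z_i)\ge\beta r/10\qquad\text{for all }k>i .
\]
Some $\xi\in\Xi$ is chosen for $n\ge M/|\Xi|$ indices $i_1<\dots<i_n$. Put $i_{n+1}=M$ and add the inequalities for the pairs $(i_l,i_{l+1})$. This yields $\xi^\T(z_M-z_{i_1})\ge n\beta r/10\ge Mr/K$.
\end{proof}

Fix $\epsilon>0$ and put $\lambda(r)=\log_2(2+Lr/\epsilon)$. We shall prove the following statement by induction on $j$.

\begin{quote}
$(\mathrm H_j)$ \ If $\dim N=j$, every initial part of a call $\Nest(N,r)$ has length at most $\Lambda_jr$ and energy at most $\nu_*r^2$. If $\|\nabla f\|>\epsilon$ at all iterates of that part, then it has at most $C_j\lambda(r)^j$ steps.
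\end{quote}
The statement $(\mathrm H_0)$ is trivial, because no step is taken.

\begin{lemma}\label{lem:chain}
Assume $(\mathrm H_j)$ and let $\dim N=j$. Then the bounds in $(\mathrm H_j)$ hold for $\Chain(N,r,q)$, with $\Lambda_j$, $\nu_*$, $C_j$ replaced by $(2K)^q\Lambda_j$, $2^{-q}\nu_*$, $(8K^2)^qC_j$.
\end{lemma}
\begin{proof}
We use induction on $q$, the case $q=0$ being $(\mathrm H_j)$. Let $r'=r/(4K)$ and $M=8K^2$. Suppose that $M$ inner calls have returned and that no test of the outer call has fired. The inner calls have the same turn test as the outer one, so each of them returned by its exit test and has displacement at least $r'$. Their total energy is at most $M\nu_*r'^2=r'^2/100$. By Lemma \ref{lem:length}, their iterates have diameter at least $Mr'/K=2r$. This is impossible, since all of them are at distance less than $r$ from $x_{\rm in}$.

Hence at most $M$ inner calls are started. The three bounds follow from $Mr'=2Kr$, $Mr'^2=r^2/2$ and $\lambda(r')\le\lambda(r)$.
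\end{proof}

Now let $j\ge1$, assume $(\mathrm H_{j-1})$, and consider a call $\Nest(N,r)$ with $\dim N=j$. An epoch consists of $jm$ main steps and $jm$ inner calls. By Lemma \ref{lem:chain} and \eqref{eq:constants}, every initial part of epoch $k$ satisfies
\begin{equation}\label{eq:epoch}
\text{length}\le A\rho_k,\qquad \text{energy}\le\Big(\frac{ja^2}{m}+jm2^{-p}\Big)\rho_k^2\le\nu\rho_k^2 .
\end{equation}
We call an epoch \emph{complete} if all its steps have been taken and no test of $\Nest(N,r)$ has fired. The key fact is that a complete epoch which stays near its snapshot locates every nearby lower point, as far as the directions in $N$ are concerned.

\begin{lemma}\label{lem:locate}
Let epoch $k$ be complete, write $\rho=\rho_k$, and suppose that its iterates are at distance less than $\rho$ from $\tilde x_k$. Let $\|z-\tilde x_k\|\le2\rho$, and let $f(z)$ be at most the value of $f$ at each iterate of the epoch. Then some iterate $y$ of the epoch satisfies
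\[
\|P_N(y-z)\|\le\rho/20 .
\]
\end{lemma}
\begin{proof}
Call $u(x)^\T(x-z)\ge0$ the \emph{depth} of a step taken at $x$. By Lemma \ref{lem:fejer} and \eqref{eq:epoch}, the depths of the $jm$ main steps add up to at most $(4+\nu)\rho^2\cdot m/(2a\rho)<m\tau\rho/4$. So fewer than $m/4$ sweeps contain a main step of depth greater than $\tau\rho$.

The epoch has energy at most $(c\rho)^2/100$ and diameter less than $2\rho$. By Lemma \ref{lem:length}, fewer than $2K/c\le m/2$ of its inner calls have displacement at least $c\rho$.

Consequently, there is a sweep in which all main steps have depth at most $\tau\rho$ and all inner calls have displacement less than $c\rho$. These inner calls returned by their turn tests. Let $y$ be the first iterate of this sweep. Let $y_1,\dots,y_j$ be the points at which its main steps are taken, and put $u_i=u(y_i)$ and $v_i=P_Nu_i$. By \eqref{eq:simple},
\[
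\|y_i-y\|\le j(c+a/m)\rho\le\tau\rho .
\]

The turn test of $\Nest(N,r)$ did not fire at $y_i$, so $\|u_i-v_i\|<\theta_j$. The turn test of the $i$-th inner call did fire there, and its subspace $N'$ contains $v_1,\dots,v_{i-1}$. Hence
\[
\dist\big(v_i,\mathrm{span}\{v_1,\dots,v_{i-1}\}\big)\ge\theta_{j-1}-\theta_j\ge\theta_{j-1}/2 .
\]
Write $v_1,\dots,v_j$, in an orthonormal basis of $N$, as the rows of a square matrix. Its determinant has absolute value at least $(\theta_{j-1}/2)^j$, and its singular values are at most $\sqrt j$. Its least singular value is thus at least $(\theta_{j-1}/(2j))^j=60j\tau$. On the other hand, $\|y-z\|\le3\rho$ gives
\[
|v_i^\T(y-z)|\le u_i^\T(y_i-z)+\|y_i-y\|+3\theta_j\rho\le3\tau\rho .
\]
Therefore $\|P_N(y-z)\|\le3\sqrt j\,\tau\rho/(60j\tau)\le\rho/20$.
\end{proof}

\begin{lemma}\label{lem:confine}
If epoch $k$ is complete, then its iterates are at distance less than $\rho_k$ from $\tilde x_k$.
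\end{lemma}
\begin{proof}
For $k=0$ this holds because the exit test did not fire. Assume it for epoch $k$, and write $\rho=\rho_k$. Suppose that $x'$ is the first iterate of a complete epoch $k+1$ with $\|x'-\tilde x_{k+1}\|\ge\rho/2$. Among the iterates from $\tilde x_k$ up to, but not including, $x'$, let $z$ have the least value of $f$. Then $\|z-\tilde x_k\|<3\rho/2$. Lemma \ref{lem:locate} provides an iterate $y$ of epoch $k$ with $\|P_N(y-z)\|\le\rho/20$.

Let $y'$ be either $\tilde x_{k+1}$ or $x'$, and put $Q=I-P_N$. By \eqref{eq:epoch}, the run from $y$ to $y'$ has length at most $2A\rho$ and energy at most $2\nu\rho^2$. All its steps are taken at points where $\|Qu(x)\|<\theta_j$. Hence the component of the displacement orthogonal to $N$, over any part of this run, is at most $2A\theta_j\rho\le\rho/2000$. Lemma \ref{lem:fejer} now gives
\begin{align*}
\|P_N(y'-z)\|^2&\le\|P_N(y-z)\|^2+2\nu\rho^2+\|Q(y-z)\|^2-\|Q(y'-z)\|^2\\
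&\le\frac{\rho^2}{400}+\frac{2\rho^2}{1000}+2\cdot3\rho\cdot\frac{\rho}{2000}<\frac{\rho^2}{100},
\end{align*}
where we used $\|Q(y-z)\|^2-\|Q(y'-z)\|^2\le2\|Q(y-z)\|\,\|Q(y'-y)\|$. Applying this to both choices of $y'$, we find $\|x'-\tilde x_{k+1}\|\le\rho/5+\rho/2000<\rho/2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:H}
The statement $(\mathrm H_j)$ holds for $0\le j\le d$. For $j\ge1$, any part of a single epoch on which $\|\nabla f\|>\epsilon$ from the start of the epoch has at most $\frac14C_j\lambda(r)^{j-1}$ steps.
\end{corollary}
\begin{proof}
Assume $(\mathrm H_{j-1})$. Summing \eqref{eq:epoch} over $k$ bounds the length by $2Ar=\Lambda_jr$ and the energy by $\frac43\nu r^2\le\nu_*r^2$. By Lemma \ref{lem:chain}, the number of steps in one epoch is at most
\[
jm\big(1+(8K^2)^pC_{j-1}\lambda(r)^{j-1}\big)\le\tfrac14C_j\lambda(r)^{j-1}.
\]

It remains to count the epochs. Suppose that epoch $k$ is complete, that $\rho_k\le\epsilon/(2L)$, and that $G=\|\nabla f(\tilde x_k)\|>\epsilon$. By Lemma \ref{lem:confine}, each of its iterates satisfies $\|\nabla f(x)-\nabla f(\tilde x_k)\|\le G/2$, and so $u(x)^\T u(\tilde x_k)\ge1/3$. The displacement of the epoch is then at least a third of its length. The main steps alone have length $ja\rho_k>3\rho_k$, which contradicts Lemma \ref{lem:confine}.

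Thus, while $\|\nabla f\|>\epsilon$, at most $1+\lceil\max\{0,\log_2(2Lr/\epsilon)\}\rceil\le4\lambda(r)$ epochs are started. This proves $(\mathrm H_j)$.
\end{proof}

We can now state the complexity of NGD.

\begin{theorem}\label{thm:upper}
Let Assumption \ref{assump} hold with $\|x_0-x^*\|\le D$, and put $R=\max\{r_0,5D\}$. Every step of NGD has length at most $R/10$, and every iterate is within $D+R/10$ of $x^*$. For each $\epsilon>0$, there is an index
\[
t\le1+C_d\,\lambda^{d-1}\Big(\lambda+\log_2\frac R{r_0}\Big),\qquad\text{where }\lambda=\log_2\Big(2+\frac{LR}\epsilon\Big),
\]
such that $\|\nabla f(x_t)\|\le\epsilon$ and $f(x_t)-f(x^*)\le\epsilon R$.
\end{theorem}
\begin{proof}
Let $r_l=2^lr_0$. By $(\mathrm H_d)$, the calls $0,\dots,l$ have total energy at most $\frac43\nu_*r_l^2\le r_l^2/100$. Hence their steps have length at most $r_l/10$. By Lemma \ref{lem:fejer} with $z=x^*$, their iterates are within $D+r_l/10$ of $x^*$.

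Call $l$ can return only by its exit test. If it does, then $r_l\le2(D+r_l/10)$, and so $r_{l+1}\le5D$. Thus all radii used are at most $R$, and at most $\log_2(R/r_0)$ calls return.

A call that returns does so during epoch $0$. While $\|\nabla f\|>\epsilon$, Corollary \ref{cor:H} bounds the cost of each such call by $C_d\lambda^{d-1}$, and the cost of the last call by $C_d\lambda^d$. This gives the bound on $t$. Finally, $f(x_t)-f(x^*)\le\|\nabla f(x_t)\|\,\|x_t-x^*\|\le\epsilon R$.
\end{proof}

\begin{remark}
We add two observations on this result.
\begin{enumerate}
\item NGD does not use $L$, $D$ or $\epsilon$. For any fixed $r_0$, the least gradient norm among the first $t$ iterates decays like $\exp(-\Omega(t^{1/d}))$.
\item No growth condition or second derivative is needed. The minimizer may be arbitrarily degenerate and need not be unique.
\end{enumerate}
\end{remark}

\subsection{NGD-BB Method}
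For strongly convex $f$, the BB step size between two outer snapshots supplies a radius that is correct up to a factor $\kappa$. This is enough, because Theorem \ref{thm:upper} depends on the radius only through logarithms. The resulting method is Algorithm \ref{alg:bb}.

\begin{algorithm}[ht]
\caption{NGD with BB step size (NGD-BB)}\label{alg:bb}
\begin{algorithmic}
\STATE \textbf{Parameters}: initial point $\hat x_0$, any $\hat\eta_0>0$
\FOR{$k=0,1,\cdots$}
    \STATE $g_k=\nabla f(\hat x_k)$
    \IF{$k>0$}
        \STATE $\hat\eta_k=\|\hat x_k-\hat x_{k-1}\|^2/(\hat x_k-\hat x_{k-1})^\T(g_k-g_{k-1})$
    \ENDIF
    \STATE Run NGD from $\hat x_k$ with $r_0=\hat\eta_k\|g_k\|$ until $\|\nabla f(x)\|\le\|g_k\|/2$
    \STATE $\hat x_{k+1}=x$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:bb}
Let Assumption \ref{assump} hold, and let $f$ be $\mu$-strongly convex with $\kappa=L/\mu$. Then NGD-BB satisfies $\|g_k\|\le2^{-k}\|g_0\|$. Its first outer iteration is finite, and each later one takes at most
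\[
1+2C_d\log_2^d(2+10\kappa)
\]
gradient steps.
\end{theorem}
\begin{proof}
Every outer iteration is finite by Theorem \ref{thm:upper}, and it halves the gradient norm by construction. Let $k\ge1$. By \eqref{eq:bb-range}, $\|g_k\|/L\le r_0\le\|g_k\|/\mu$. Strong convexity allows us to take $D=\|g_k\|/\mu$, so that $R=5\|g_k\|/\mu$ and $R/r_0\le5\kappa$. Apply Theorem \ref{thm:upper} with $\epsilon=\|g_k\|/2$, for which $LR/\epsilon=10\kappa$.
\end{proof}

\section{A Lower Bound for Adaptive Step Sizes}\label{sec:lower}
In this section, we show that the exponent $d$ in Theorem \ref{thm:upper} cannot be lowered. A rule may now choose any real $\eta_t$ as a deterministic function of $L$, $D$, $\epsilon$, and of the function values and gradients at $x_0,\dots,x_t$.

\begin{theorem}\label{thm:lower}
Let $\ell\ge3$ be an integer with $LD/\epsilon\ge2^{(13+2d)4^d\ell}$. Consider any deterministic step size rule that always keeps $\|x_{t+1}-x_t\|\le2^\ell D$. There is a function satisfying Assumption \ref{assump}, with $\|x_0-x^*\|\le D$, on which
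\[
\|\nabla f(x_t)\|>\epsilon\qquad\text{for all }t<(\ell-1)^d .
\]
\end{theorem}

The proof combines two standard tools, the one-dimensional resisting oracle \cite{nemirovski} and local smoothing \cite{guzman}. We arrange one-dimensional oracles in a tree, so that each bisection step in one coordinate forces a full bisection in the next. After translating and rescaling, we may assume $x_0=0$ and $D=1$. We write $T=(\ell-1)^d\ge2$, and consider the times $n=0,\dots,T-1$.

\subsection{One-Dimensional Nodes}
A \emph{node} with parameters $(\sigma,w)$ is a growing list of functions on $\br$,
\[
V_k(\xi)=b_k+\sigma_k|\xi-c_k|,\qquad \sigma_k=8^{-k}\sigma,\qquad w_k=16^{-k}w,
\]
which starts with $V_0(\xi)=\sigma|\xi|$. The two affine branches of each $V_k$ are the \emph{lines} of the node, and $\varphi$ is the maximum of all current lines. The node is \emph{open} while its latest index $k$ is less than $\ell$. Set
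\[
\gamma=\frac{\sigma_\ell w_\ell}{T},\qquad \delta=\frac{\gamma}{2\sigma}\le w_\ell,\qquad \omega_n=1-\frac n{2T}.
\]

The node is queried at most once at each time. Suppose it is queried at a point $\xi$ at time $n$. If it is open and $|\xi-c_k|<\omega_{n+1}w_k$, then it is \emph{refined}: we append $V_{k+1}$ with
\[
c_{k+1}=c_k-\frac{s\varrho}2,\qquad b_{k+1}=b_k+\frac{13}{16}\sigma_k\varrho,
\]
where $\varrho=\omega_{n+1/2}w_k\in[w_k/2,w_k]$, and $s=\pm1$ satisfies $s(\xi-c_k)\ge0$. Otherwise the node is unchanged. After this update, a line is \emph{relevant} to the query if its value at $\xi$ exceeds $\varphi(\xi)-\gamma$.

\begin{lemma}\label{lem:node}
A node has the following properties.
\begin{enumerate}
\item[(a)] $\sigma|\xi|\le\varphi(\xi)\le\sigma|\xi|+\sigma w$ for all $\xi$.
\item[(b)] A line added after a query at $\xi$ has value at most $\varphi(\xi)-\gamma$ at $\xi$. In particular, $\varphi(\xi)$ does not change later.
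\item[(c)] If the node is open just before a query, then the slopes of all relevant lines have the same sign and absolute value at least $8^{-\ell}\sigma$.
\item[(d)] Suppose that the node is refined at $\xi$. This query has exactly one relevant line, and that line is new. As long as the later queries stay within $\delta$ of $\xi$, they cause no refinement and have the same single relevant line.
\end{enumerate}
\end{lemma}
\begin{proof}
At a refinement, the definitions give for every $\xi'$
\begin{equation}\label{eq:vee}
V_k(\xi')-V_{k+1}(\xi')\ge\tfrac78\sigma_k\big(|\xi'-c_k|-\varrho\big),
\end{equation}
with equality when $s(\xi'-c_k)\ge0$. We also note that $\sigma_kw_k/T\ge128\gamma$ for $k<\ell$.

Let $I_k=[c_k-w_k,c_k+w_k]$. On $I_{k+1}$ we have $|\xi'-c_k|\le5\varrho/8$. Hence $I_{k+1}\subset I_k$, and $V_k\le b_{k+1}\le V_{k+1}$ on $I_{k+1}$. By induction, $\varphi=V_k$ on $I_k$ when $k$ is the latest index.

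(a) By \eqref{eq:vee}, $V_{k+1}\le V_k$ outside $[c_k-\varrho,c_k+\varrho]$. Inside this interval, $V_{k+1}\le V_k(c_k+s\varrho)$, and $c_k+s\varrho\in I_0$. Induction gives $V_k(\xi')\le\sigma\max\{|\xi'|,w\}$ for all $k$. The lower bound comes from $V_0$.

(b) We claim that if the node is open just before time $n$, then every earlier query point $\xi'$ satisfies $|\xi'-c_k|\ge\omega_nw_k$. A query without refinement preserves this claim. After a refinement, the current and all earlier query points are at distance at least $\varrho/2\ge4w_{k+1}$ from $c_{k+1}$, so the claim is again preserved. Since $\omega_nw_k-\varrho=w_k/(4T)$, inequality \eqref{eq:vee} gives $V_{k+1}(\xi')\le V_k(\xi')-28\gamma$.

(c) Let $k$ be the latest index after the update. Then $|\xi-c_k|\ge w_k/2$. Consider a line whose slope has the sign opposite to $\xi-c_k$. Its value at $\xi$ is at most
\[
\varphi(c_k)=b_k\le V_k(\xi)-\sigma_kw_k/2\le\varphi(\xi)-\gamma,
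\]
so it is not relevant. Every slope has absolute value at least $\sigma_\ell$.

(d) We have $\xi\in I_k$ and $|\xi-c_k|<\varrho-w_k/(4T)$. By the equality case of \eqref{eq:vee}, $V_{k+1}(\xi)$ exceeds the value of every old line by at least $28\gamma$. It exceeds the value of the other new line by $2\sigma_{k+1}|\xi-c_{k+1}|\ge\sigma_kw_k/16\ge8\gamma$. Moving the point by at most $\delta$ changes these differences by at most $2\sigma\delta=\gamma$. It also keeps the point at distance at least $3w_{k+1}$ from $c_{k+1}$, so no refinement occurs.
\end{proof}

\subsection{Construction of the Objective}
Let $Z=2^{(12+2d)\ell}$, $z_1=Z$ and $z_{i+1}=z_i^4$. A node of \emph{level} $i$ acts on the coordinate $x^{(i)}$ and has parameters
\[
\sigma^{(i)}=\epsilon z_i,\qquad w^{(i)}=z_i^{-2}.
\]
Denote its values of $\gamma$ and $\delta$ by $\gamma^{(i)}$ and $\delta^{(i)}$. Put $S_i=\sum_{j\ge i}\sigma^{(j)}w^{(j)}$ and $\zeta=w^{(d)}/Z$. Since $T\le2^{d\ell}$, we have $Z\ge2^{11\ell+2}T^2$. Also $\sigma^{(i+1)}/\sigma^{(i)}\ge Z/w^{(i)}$ and $S_{i+1}\le2\sigma^{(i)}w^{(i)}/Z^3$. These inequalities and the hypothesis on $L/\epsilon$ give
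\begin{equation}\label{eq:scales}
S_{i+1}\le\frac{\gamma^{(i)}}2,\qquad 2\sigma^{(i)}\zeta\le\frac{\gamma^{(i)}}2,\qquad
\frac{2^\ell\sigma^{(i)}}{8^{-\ell}\sigma^{(i+1)}}\le\frac{\delta^{(i)}}T,\qquad \frac{\sqrt d\,\sigma^{(d)}}L\le\frac\zeta2 ,
\end{equation}
where the third inequality is for $i<d$.

There is a single node of level $1$, the root. Every line of a node of level $i<d$ has its own child node of level $i+1$, created together with that line. To process the iterate $x_n$, we query the root at $x_n^{(1)}$. We then query the child of each relevant line at $x_n^{(2)}$, and so on down the tree.

After time $T-1$, define recursively, for each node $v$ of level $i$,
\[
F_v(x)=\max_{\text{lines }\alpha\text{ of }v}\big\{\alpha(x^{(i)})+F_{\mathrm{child}(\alpha)}(x)\big\},
\]
where the last term is zero for $i=d$. Let $F=F_{\rm root}$, and let
\[
f(x)=\min_y\Big\{F(y)+\frac L2\|y-x\|^2\Big\}.
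\]
This Moreau envelope is convex, has an $L$-Lipschitz gradient, and has the same minimizers as $F$. By Lemma \ref{lem:node}(a),
\begin{equation}\label{eq:subtree}
0\le F_v(x)-\sum_{j\ge i}\sigma^{(j)}|x^{(j)}|\le S_i .
\end{equation}
In particular, $F$ has a minimizer $x^*$, and $\|x^*\|\le S_1/\sigma^{(1)}\le2w^{(1)}\le1$.

A path of relevant lines $\alpha_1,\dots,\alpha_d$ from the root defines the affine function $\sum_i\alpha_i(x^{(i)})$. Let $\widetilde F_n$ be the maximum of these functions over all paths that are relevant at time $n$. It is known as soon as $x_n$ has been processed.

\begin{lemma}\label{lem:local}
The function $f$ and the Moreau envelope of $\widetilde F_n$ have the same value and gradient at $x_n$. Moreover, $\nabla f(x_n)$ is a convex combination of the slope vectors of the relevant paths.
\end{lemma}
\begin{proof}
Consider a node of level $i$ queried at time $n$. By Lemma \ref{lem:node}(b), each of its final lines that is not relevant at time $n$ lies at least $\gamma^{(i)}$ below the highest line at $x_n^{(i)}$. Within distance $\zeta$ of $x_n$, this gap shrinks by at most $2\sigma^{(i)}\zeta$. By \eqref{eq:subtree}, the contributions of two children differ by at most $S_{i+1}$. So, by \eqref{eq:scales}, such a line can be dropped from the maximum. Descending the tree, we get $F=\widetilde F_n$ on the ball of radius $\zeta$ about $x_n$.

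Both functions are $\sqrt d\,\sigma^{(d)}$-Lipschitz. By \eqref{eq:scales}, their proximal points at $x_n$ are within $\zeta/2$ of $x_n$, and therefore coincide. If $y$ is this common point, then $\nabla f(x_n)=L(x_n-y)\in\partial\widetilde F_n(y)$.
\end{proof}

We answer the rule at time $n$ with the envelope of $\widetilde F_n$. By Lemma \ref{lem:local}, the resulting iterates are exactly those that the rule generates on $f$.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Call a node \emph{selected} at time $n$ if every relevant path passes through it. Call it \emph{protected} if, from its creation on, it is selected at each time just before which it is open. The root is protected. By Lemmas \ref{lem:node}(c) and \ref{lem:local}, if a node of level $i$ is selected at time $n$ and is open just before that time, then
\begin{equation}\label{eq:steep}
|\partial_if(x_n)|\ge8^{-\ell}\sigma^{(i)} .
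\end{equation}

Let $v$ be a protected node of level $i<d$ that is refined at time $n$ and remains open. Let $v'$ be the child of its single relevant line. We claim that $v'$ is protected, and that $v$ is not refined again up to and including the time at which $v'$ closes.

To see this, we show by induction on $n'\ge n$ that, as long as $v'$ is open just before time $n'$,
\begin{equation}\label{eq:frozen}
|x_{n'}^{(i)}-x_n^{(i)}|\le(n'-n)\,\delta^{(i)}/T .
\end{equation}
Suppose that \eqref{eq:frozen} holds up to time $n'$. By Lemma \ref{lem:node}(d), $v$ has not been refined since time $n$ and still has the same single relevant line. So $v$ is open and selected, and hence $v'$ is selected. Thus \eqref{eq:steep} holds at level $i+1$ and time $n'$, while $|\partial_if|\le\sigma^{(i)}$ everywhere. The next step is parallel to $\nabla f(x_{n'})$ and has length at most $2^\ell$. By \eqref{eq:scales}, it changes the coordinate $i$ by at most $\delta^{(i)}/T$. This proves \eqref{eq:frozen} and the claim.

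A node of level $d$ needs at least $\ell$ queries to close. For a protected node of level $i<d$, each of its first $\ell-1$ refinements creates a protected child, which must close before the next refinement. By downward induction on $i$, a protected node of level $i$ needs at least $(\ell-1)^{d-i+1}$ queries to close. Hence the root is open just before each time $n\le T-1$. By \eqref{eq:steep}, $\|\nabla f(x_n)\|\ge8^{-\ell}\epsilon Z>\epsilon$ for all these $n$.
\end{proof}

With $r_0=D$, the steps of NGD have length at most $D/2$. Theorems \ref{thm:upper} and \ref{thm:lower} therefore match.

\begin{corollary}\label{cor:tight}
Fix $d$. Among deterministic step size rules with step lengths at most $D$, the optimal worst-case number of steps needed to reach $\|\nabla f(x_t)\|\le\epsilon$ is
\[
\Theta\big(\log^d(LD/\epsilon)\big)\qquad\text{as }LD/\epsilon\to\infty .
\]
\end{corollary}

\section{Conclusion}\label{sec:con}
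We nested epoch-wise step size rules to obtain the methods NGD and NGD-BB. In fixed dimension, they reduce the complexity of plain gradient descent from polynomial to polylogarithmic, in the accuracy for smooth convex functions and in the condition number for strongly convex ones. We also showed that the power $d$ of the logarithm is exact in the convex case, for deterministic rules with bounded step lengths. Our lower bound does not cover randomized rules, arbitrarily long steps, or line searches that evaluate and reject trial points. We also do not know how small the constant $C_d$ can be made.

\end{document}
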